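# KPZ fluctuations for random-bond Ising interfaces and stretched polymers at small disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interface of the planar random-bond Ising model, at every subcritical temperature, is governed by the KPZ equation when the disorder is small. The same holds for stretched polymers on $\mathbb Z^2$. The approximation is quantitative. For length $N$ and disorder of strength $N^{-\alpha}$, $20/81<\alpha<1/4$, it gives Tracy–Widom fluctuations, pinning, and the roughness exponent $2/3$. For fixed small disorder, it gives the sharp asymptotics of the gap between the quenched and annealed surface tensions.

## 1 Introduction and Results

Huse and Henley [HH] proposed to describe a domain wall in a planar ferromagnet with random couplings by a directed path in a random potential. They predicted that a wall of length $N$ is pinned by the impurities, that it wanders over distances of order $N^{2/3}$, and that its free energy fluctuates on the scale $N^{1/3}$. Without impurities, the wall is a Brownian bridge on the scale $N^{1/2}$ [GI].

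For directed paths, much of this picture has been established at small disorder. A potential of strength $\sigma$ starts to be felt at length $\sigma^{-4}$. On that scale the partition function converges [AKQ1] to the fundamental solution $\mathcal Z(s,x;t,y)$ of the Itô stochastic heat equation
$$\partial_t\mathcal Z=\tfrac12\partial_y^2\mathcal Z+\mathcal Z\,W, \tag{1.1}$$
where $W$ is space-time white noise. The function $\log \mathcal Z$ solves the KPZ equation, and its long-time behaviour displays the exponents $1/3$ and $2/3$ [ACQ, QS, Vi].

An actual Ising interface is not a directed path. It has overhangs, and its weight depends on all the couplings through the surrounding phases. The stretched polymers of Ioffe and Velenik retain the first of these features. In dimensions four and higher they are diffusive at very weak disorder [IV1, IV2], whereas in the plane the disorder is always strong [Zy].

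The aim of this paper is to derive the Huse–Henley picture at small disorder for planar stretched polymers and for the Ising interface itself.

### 1.1 Class of Models

**Random environment.** The variables $\omega$ are i.i.d. and bounded, with mean zero and variance one. They are indexed by the sites of $\mathbb Z^2$ for polymers, and by its edges for the Ising model. The strength $\sigma>0$ of the disorder is small. *Column $n$* is the set $\{n\}\times\mathbb Z$, and the *strip $[a,a')$* consists of the columns $a,\dots,a'-1$.

**Stretched polymers.** Fix $\lambda>0$. We work in the crossing ensemble with potential $\lambda+\sigma\omega$:
$$Z_{a,a'}(x,y)=\sum_\gamma\prod_{0\le i<|\gamma|}\tfrac14 e^{-\lambda-\sigma\omega_{\gamma_i}} .$$
The sum is over nearest-neighbour paths from $(a,x)$ to $(a',y)$ which stay in the strip $[a,a')$ until their last step. The quenched measure $\mathbb Q_N^\omega$ is obtained by normalising the weights in $Z_{0,N}(0,0)$. We write $\Gamma$ for the set of visited sites.

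**Ising interfaces.** Fix $\beta>\beta_c=\frac12\log(1+\sqrt2)$. Spins live on the faces of $\mathbb Z^2$, and two spins separated by an edge $e$ have coupling $J_e=1+\sigma\omega_e$. The spins outside $R=[a,a'-1]\times[-M,M]$ are frozen. The Hamiltonian involves the edges of $R$ and the horizontal edges leaving $R$ to the right. In the Dobrushin boundary condition, the frozen spins are $+$ above, and $-$ below, the union of $R$ with the half-lines $(-\infty,a]\times\{x\}$ and $[a'-1,\infty)\times\{y\}$.

Let $Z_{a,a'}(x,y)$ be the limit, as $M\to\infty$, of the ratio of the Dobrushin and the $+$ partition functions. Put $q_e=e^{-2\beta J_e}$. By Kramers–Wannier duality,
$$Z_{a,a'}(x,y)=q_{e'}\,\langle s_{(a,x)}s_{(a'-1,y)}\rangle^* . \tag{1.2}$$
Here $e'$ joins $(a'-1,y)$ to $(a',y)$, and $\langle\cdot\rangle^*$ is the Ising model on the sites of the strip, with free boundary conditions and couplings $\tanh^{-1}q_e$.

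Let $\mathbb Q_N^\omega$ be the Dobrushin Gibbs measure in the strip $[0,N)$ with $x=y=0$. The interface $\Gamma$ is the set of sites connected to $(0,0)$ by edges of the strip which separate opposite spins. It crosses the strip.

**Scales.** The relevant constants of the pure models are $\chi=1/\sinh\tau$ and:

| | $\tau$ | $A$ |
|---|---|---|
| Polymer | $\cosh^{-1}(2e^\lambda-1)$ | $\coth(\tau/2)$ |
| Ising | $2\beta+\log\tanh\beta$ | $2\beta\coth 2\beta$ |

They are the diffusivity, the surface tension, and the sensitivity of the surface tension to the disorder. Set
$$L=\frac{\chi}{(\sigma A)^2},\qquad N_\sigma=\frac{\chi}{(\sigma A)^4},\qquad T=\frac N{N_\sigma}. \tag{1.3}$$

In both models $e^{-CN}\le Z_{0,N}(0,0)\le1$, and $Z_{a,a'}(0,0)$ is supermultiplicative over adjacent strips. In the Ising case this follows from (1.2) and Griffiths' inequalities. Hence the quenched and annealed surface tensions
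$$\tau^{\mathsf q}=-\lim_N\tfrac1N\mathbb E\log Z_{0,N}(0,0),\qquad \tau^{\mathsf a}=-\lim_N\tfrac1N\log\mathbb E Z_{0,N}(0,0)$$
exist, and $-N\tau^{\mathsf q}\ge \mathbb E\log Z_{0,N}(0,0)$ for every $N$.

### 1.2 The Results

Let $\mathcal A,\mathcal A'$ be independent Airy$_2$ processes, and let $\Xi$ be the maximiser of $\mathcal A(y)+\mathcal A'(y)-2y^2$. With a constant $\kappa>0$ depending only on $\lambda$, respectively $\beta$, define
$$F_N(y)=\log Z_{0,N}(0,\lfloor Ly\rfloor)+N\tau^{\mathsf a}+\log(L/\kappa).$$

**Theorem A.** *In either model, let $N\to\infty$ and $\sigma=\sigma_N\to0$.*

*(i) If $T\to T_\infty\in(0,\infty)$, then $F_N$ converges in law, locally uniformly, to $\log\mathcal Z(0,0;T_\infty,\cdot)$.*

*(ii) Suppose that $T\to\infty$ and $T\le\sigma^{-1/20}$, as is the case for $\sigma=N^{-\alpha}$ with $\frac{20}{81}<\alpha<\frac14$. Then, in law and locally uniformly,*
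$$\frac{F_N(2^{1/3}T^{2/3}y)+T/24}{(T/2)^{1/3}}\ \Longrightarrow\ \mathcal A(y)-y^2 .$$
*In particular, $\log Z_{0,N}(0,0)$ has GUE Tracy–Widom fluctuations on the scale $(\sigma^4A^4N/2\chi)^{1/3}$.*

*(iii) In the regime of (ii), with $N$ even, there are heights $X_N(\omega)$ such that*
$$\frac{X_N}{(\chi\sigma^2A^2N^2/2)^{1/3}}\ \Longrightarrow\ \Xi ,$$
*and such that $\sigma^2\max\{|z-X_N|:(N/2,z)\in\Gamma\}$ is tight under $\mathbb E\,\mathbb Q^\omega_N$.*

Thus the environment selects a height of order $\sigma^{2/3}N^{2/3}$, and pins the interface within a distance of order $\sigma^{-2}$ from it. In the second result the length tends to infinity first, at fixed disorder.

**Theorem B.** *In either model, as $\sigma\to0$,*
$$\tau^{\mathsf q}-\tau^{\mathsf a}=\frac{A^4\sinh\tau}{24}\,\sigma^4\,(1+o(1)).$$

Theorem A requires the disorder to vanish with $N$. The exponents $1/3$ and $2/3$ at fixed $\sigma$ are not proved here. We have not optimised the number $1/20$.

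We turn to earlier work. For directed polymers, the analogue of Theorem A(i) is due to Alberts, Khanin and Quastel [AKQ1], and that of Theorem B to Nakashima [Na]. Tracy–Widom limits with $\alpha<1/4$ were obtained by Krishnan and Quastel [KQ] and by Ransford [Ra]. Their proofs exchange the weights one by one with those of the log-gamma polymer, which uses that both models are sums over the same directed paths. Approximations of (1.1) by noises correlated in time are treated in [HP, GT].

The closest result for undirected paths is that of Quastel, Ramírez and Virág [QRV], who obtain the KPZ equation from a planar Brownian polymer in white noise. Their model is Wick-ordered, which removes the self-interaction of the annealed path. For the random-bond Ising model, Wouts [Wo] separated the quenched and annealed surface tensions at low temperatures, for a class of coupling distributions. To our knowledge, no KPZ limit was known for the Ising interface at any positive temperature.

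### 1.3 Comparison with the Stochastic Heat Equation

Write the solution of (1.1) in lattice units: for real $x,y$,
$$\mathcal Z_{a,a'}(x,y)=L^{-1}\mathcal Z\big(a/N_\sigma,\,x/L;\ a'/N_\sigma,\,y/L\big).$$
Its mean $g_{a,a'}(x,y)$ is the Gaussian density of variance $\chi(a'-a)$. Put $\hat Z_{a,a'}=e^{(a'-a)\tau^{\mathsf a}}Z_{a,a'}$. An event has *overwhelming probability* if its complement has probability $O(\sigma^K)$ for every $K$.

**Theorem C.** *Fix $T_0\in(0,1]$. For each small $\sigma$ there is a coupling of $\omega$ and $W$ with the following property. Uniformly in $a$, and in $N$ with $T_0\le T\le\sigma^{-1/20}$, with overwhelming probability,*
$$\sup_{|x|,|y|\le\sigma^{-1/10}L}\ \bigg|\log\frac{\hat Z_{a,a+N}(\lfloor x\rfloor,\lfloor y\rfloor)}{\kappa\,\mathcal Z_{a,a+N}(x,y)}\bigg|\le\sigma^{1/100}. \tag{1.4}$$

By the Kac–Ward formula, the Ising partition function is that of a stretched polymer with signs. In Section 2 we construct a renewal structure which tolerates signs. It replaces the decomposition into cone-confined pieces of [IV2]. As in that paper, we then use Sinai's expansion [Si], and obtain a *relative* approximation over a length $N_\sigma$. Since $\mathcal Z$ is positive, relative errors merely add up under concatenation. This is what allows $T$ to be polynomially large.

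Constants $c,C$ may depend on $\lambda$ or $\beta$, on $T_0$ and on the law of $\omega$, but not on $\sigma$ or $N$.

## 2 Irreducible Decomposition and Basic Partition Functions

### 2.1 Walk Representation

A *walk* is a sequence of directed edges, each starting where the previous one ends. If $f$ can follow $e$, put
$$\mathsf P(e,f)=\tfrac14e^{-\lambda}\ \ \text{(polymer)},\qquad \mathsf P(e,f)=e^{-2\beta}e^{i\angle(e,f)/2}\,\mathbf 1_{\{f\text{ is not the reverse of }e\}}\ \ \text{(Ising)},$$
where $\angle(e,f)\in\{0,\pm\pi/2\}$ is the turning angle. All other entries vanish.

Let $\iota(f)$ be the initial site of $f$, respectively the undirected edge $f$. Put $u_\iota=e^{-\sigma\omega_\iota}-1$, respectively $u_\iota=e^{-2\beta\sigma\omega_\iota}-1$. Define $\mathsf P_\omega=\mathsf P(1+\mathsf U)$, where $\mathsf U=\operatorname{diag}(u_{\iota(f)})$.

The operator $\mathsf P$ is a direct sum of $4\times4$ blocks, one for each site. In the Ising case the block is a circulant with eigenvalues $e^{-2\beta}(1\pm\sqrt2)$. The $\ell^2$ norm of $\mathsf P$ is therefore $e^{-\lambda}$, respectively $(1+\sqrt2)e^{-2\beta}$. The latter is less than one exactly when $\beta>\beta_c$, an observation from [KLM, Lis]. For small $\sigma$ we thus have $\|\mathsf P_\omega\|\le e^{-c}$.

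For a set $D$ of directed edges, let
$$\mathsf G^D_\omega=\sum_{r\ge0}\mathsf P_\omega(\mathbf 1_D\mathsf P_\omega)^r .$$
This is the sum over walks whose intermediate edges lie in $D$. Walks with at least $r$ steps contribute at most $Ce^{-cr}$ to any entry. In particular, the entries decay exponentially with the distance, uniformly in $D$.

Let $e_{n,x}$ be the directed edge from $(n-1,x)$ to $(n,x)$.

**Lemma 2.1.** *If $D$ is the set of directed edges of the strip $[0,N)$, then $Z_{0,N}(x,y)=\mathsf G_\omega^D(e_{0,x},e_{N,y})$.*

*Proof.* For polymers this is the definition. For the Ising model we use the Kac–Ward formula [KW, KLM]. On a finite planar graph with straight edges and weights $q_e$, the square of the generating function of even subgraphs equals $\det(1-\Lambda)$, where $\Lambda(e,f)=q_fe^{i\angle(e,f)/2}$ on non-backtracking pairs.

Add to $R$ a polygonal line which leaves through $e_{N,y}$, passes above $R$, and returns through $e_{0,x}$. Its first edge keeps its weight, one other edge gets weight $s$, and the remaining ones get weight $1$. The logarithmic derivative of the generating function at $s=0$ is the ratio of partition functions in the definition of $Z_{0,N}(x,y)$.

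The derivative of $\log\det(1-\Lambda)$ at $s=0$ is minus the sum over closed walks which traverse the added line exactly once. That line turns by $2\pi$, and so contributes a factor $-1$. The rest of the walk turns by a multiple of $2\pi$, so the two orientations give equal real contributions. This proves the formula in $R$. Now let $M\to\infty$, using the uniform bound on long walks. $\square$

Define $\mathsf K_n(x,y)=\mathsf G^D_\omega(e_{n,x},e_{n+1,y})$, with $D$ the directed edges of the strip $[0,n+1)$. Define $\mathsf H_n$ in the same way, with $D$ the directed edges of the half-plane of columns $\le n$. These kernels are real. Cutting a walk at its first entrance into each column gives
$$Z_{0,N}=\mathsf K_0\mathsf K_1\cdots\mathsf K_{N-1}. \tag{2.1}$$
Walks with fewer than $\max(n,|x-y|)$ steps contribute equally to $\mathsf K_n$ and $\mathsf H_n$. Hence
$$|\mathsf K_n(x,y)-\mathsf H_n(x,y)|\le Ce^{-c(n+|x-y|)}. \tag{2.2}$$

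### 2.2 The Pure Models

Let $\sigma=0$. In the Ising case, allow for different horizontal and vertical weights $q_j=e^{-2\beta J_j}$, $j=1,2$, with $J_j$ close to $1$. The determinant of the Fourier symbol of $1-\mathsf P$ is $d_0-d_1\cos k_1-d_2\cos k_2$. For polymers $(d_0,d_1,d_2)=(1,e^{-\lambda}/2,e^{-\lambda}/2)$. For the Ising model [KW],
$$d_0=(1+q_1^2)(1+q_2^2),\qquad d_1=2q_1(1-q_2^2),\qquad d_2=2q_2(1-q_1^2).$$
The determinant is positive on the torus, since $\|\mathsf P\|<1$.

The kernel $\mathsf H_n$ is now a convolution. Let $\hat{\mathsf H}(k)$ be its Fourier transform, and let $v_n(k)$ be that of $y\mapsto(1-\mathsf P)^{-1}(e_{0,0},e_{n,y})$. Cutting at first entrances gives $v_n=\hat{\mathsf H}^nv_0$. We have $v_n\to0$, and $v_0\ne0$ because $\operatorname{Re}(1-\mathsf P)^{-1}\ge\frac12$. By Cramer's rule, for all large $n$,
$$d_1(v_{n+1}+v_{n-1})=2(d_0-d_2\cos k)v_n .$$
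Therefore either $\hat{\mathsf H}(k)=0$, or
$$\hat{\mathsf H}(k)=e^{-\gamma(k)},\qquad \cosh\gamma(k)=(d_0-d_2\cos k)/d_1,\quad\gamma(k)>0. \tag{2.3}$$
By continuity, the same alternative holds for all $k$. The first is impossible, since (2.1) and (2.2) would then contradict $Z_{0,N}(0,0)\ge e^{-CN}$.

For polymers $\gamma(0)=\tau$, and we put $A_1=\partial_\lambda\tau=\coth(\tau/2)$. For the Ising model $\gamma(0)=2\beta J_1+\log\tanh\beta J_2$. Its derivatives at $J_1=J_2=1$ are $A_1=2\beta$ and $A_2=2\beta/\sinh2\beta$. In both cases $\sum_jA_j^2=A^2$. We call $j$ the *type* of a disorder variable.

In the isotropic case, (2.3) reads $\cosh\gamma(k)=\cosh\tau+1-\cos k$ for both models. The Ising kernel thus coincides with the polymer kernel having the same $\tau$, and so is positive. Consequently
$$\mathsf p=e^\tau\mathsf H_n\big|_{\sigma=0}$$
is a symmetric, strictly positive probability distribution on $\mathbb Z$, with exponential tails and variance $\gamma''(0)=\chi$.

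### 2.3 Irreducible Pieces

Attach each disorder variable to a site; an edge is attached to its left or lower endpoint. Expanding in $\mathsf U$ gives
$$\mathsf G_\omega^D=\sum_{k\ge0}\mathsf G^D(\mathbf 1_D\mathsf U\,\mathsf G^D)^k(1+\mathsf U), \tag{2.4}$$
where $\mathsf G^D$ is the pure operator. Thus $e^\tau\mathsf H_n(x,x+y)$ is a power series $\sum_Ic(y,I)u^{I+(0,x)}$, indexed by finite multisets $I$ of disorder variables. On such kernels we use the submultiplicative norm
$$\sum_{y,I}|c(y,I)|\,\varrho^{|I|}e^{\nu'\,\mathrm{wd}(y,I)},$$
where $\mathrm{wd}(y,I)$ is the maximum of $|y|$ and of the absolute heights of the variables in $I$.

Write $e^\tau\mathsf H_n=\mathsf p+\sum_{j\ge0}\mathsf H_{n,j}$, where $\mathsf H_{n,j}$ collects the monomials whose leftmost variable lies in column $n-j$. Since $\mathsf G^D$ decays exponentially, (2.4) shows that, for a small $\nu>0$, all $\nu'\le\nu$ and all small $\varrho$,
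$$\sum_je^{6\nu j}\|\mathsf H_{n,j}\|\le C\varrho .$$
We take $6\nu$ smaller than the rate in (2.2). We then fix $\nu'$ and $\varrho$ so small that $\|\mathsf p\|+C\varrho\le e^\nu$.

Consider a product over consecutive $n$, each factor being $\mathsf p$ or some $\mathsf H_{n,j}$. Say that $\mathsf H_{n,j}$ *covers the cuts* $l$ with $n-j<l\le n$. A product over $0\le n<m$ is *irreducible* if it covers the cuts $1,\dots,m-1$ but not the cut $0$. The indices $j$ in such a product add up to at least $m-1$. Hence the sum of all irreducible products of length $m$ has norm at most $e^{-2\nu(m-1)}e^{\nu m}$.

Index the monomials of this sum by *pieces* $\pi=(m,y,I)$, with coefficients $c(\pi)$. Put $|\pi|=m+\mathrm{wd}(y,I)$. The variables in $I$ lie in the strip $[0,m)$, and
$$\sum_\pi|c(\pi)|\,\varrho^{|I|}e^{c|\pi|}<\infty . \tag{2.5}$$
The pieces with $I=\varnothing$ have $m=1$ and coefficients $\mathsf p(y)$.

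If $I=\{\iota\}$, define $\alpha(\pi)$ by $c(\pi)u_\iota=-\sigma\alpha(\pi)\omega_\iota+O(\sigma^2)$. Such pieces come from the linear part of $\mathsf p^{m-1}\mathsf H_{m-1,m-1}$, and $\mathsf p$ has mass one. Summing their coefficients therefore amounts to differentiating the mass $e^{\tau-\gamma(0)}$ of $e^\tau\mathsf H_n$ under a uniform shift of all variables of one type. This gives
$$\sum_{\pi:\ I=\{\iota\},\ \iota\text{ of type }j}\alpha(\pi)=A_j . \tag{2.6}$$

The weight of the piece $\pi$ placed at $v\in\mathbb Z^2$, and the annealed weights, are
$$f^\omega_\pi(v)=e^{-\mu m}c(\pi)\,u^{I+v},\qquad \mathbf f(m,y)=\sum_I\mathbb Ef^\omega_{(m,y,I)}(0).$$
Since $|u_\iota|\le C\sigma$, (2.5) allows us to choose $\mu=O(\sigma)$ such that $\sum\mathbf f=1$. By reflection symmetry, $\mathbf f$ is even in $y$.

The *basic partition function* $t^\omega_{a,a'}(x,y)$ is the sum of the products of weights over all concatenations of pieces leading from $(a,x)$ to $(a',y)$. It depends only on the disorder in the strip $[a,a')$. Successive pieces use disjoint columns, so its mean is $\mathbf t(a'-a,y-x)$, where $\mathbf t=\sum_{k\ge0}\mathbf f^{*k}$.

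**Lemma 2.2.** *Let $a=0$ or $a\ge1/\sigma$, and put $G_{a,a'}=e^{(\tau-\mu)(a'-a)}\mathsf K_a\cdots\mathsf K_{a'-1}$. Then*
$$G_{a,a'}=\sum_{m=0}^{a'-a}b^\omega_m\,t^\omega_{a+m,a'},\qquad |b_m^\omega(x,x+z)-b_m(z)|\le C\sigma^{1/2}e^{-c(m+|z|)}, \tag{2.7}$$
*where $b_m^\omega$ depends only on the columns $<a+m$. If $a\ge1/\sigma$, then $b_m(z)=\mathbf 1_{\{m=z=0\}}$. If $a=0$, then $b$ is deterministic and independent of $\sigma$, $|b_m(z)|\le Ce^{-c(m+|z|)}$, and $\kappa:=\sum_{m,z}b_m(z)>0$.*

*Proof.* Write $e^\tau\mathsf K_n=\mathsf p+\sum_{j\le n-a}\mathsf H_{n,j}+\mathsf R_n$, and declare that $\mathsf R_n$ covers the cuts $a,\dots,n$. Expand the product, and let $a+m$ be the first uncovered cut in $[a,a']$. The factors from there on split at the uncovered cuts into irreducible products, and sum to $t^\omega_{a+m,a'}$. The earlier factors, multiplied by $e^{-\mu m}$, define $b_m^\omega$.

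We now use the norm $\sum_ze^{\nu'|z|}\sup_{x,\omega}|\mathsf R(x,x+z)|$. By (2.2),
$$\|\mathsf R_n\|\le Ce^{-6\nu n}+C\sigma e^{-6\nu(n-a)}.$$
Give each term a factor $e^{2\nu}$ for every cut that it covers. The products of length $m$ then have total norm at most $Ce^{\nu m}$. Those entering $b^\omega_m$ cover $m$ cuts, so $\|b_m^\omega\|\le Ce^{-cm}$.

If $a\ge1/\sigma$ and $m\ge1$, some factor $\mathsf R_n$ must occur, and we gain a factor $\sigma$.

If $a=0$, let $b$ be the value of $b^\omega$ at $\sigma=0$. By (2.4), $\mathsf R_n$ differs from its value at $\sigma=0$ by $O(\sigma)$. Taking the geometric mean with the preceding bound, the difference is $O(\sigma^{1/2}e^{-3\nu n})$. Changing one factor at a time gives (2.7).

Finally, $\kappa$ is the infinite product of the masses of the pure kernels $e^\tau\mathsf K_n$. These masses are $1+O(e^{-cn})$, and their partial products are positive by (2.1). Hence $\kappa>0$. $\square$

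## 3 Proof of Theorem C

### 3.1 Three Main Inputs

We need a local limit theorem for $\mathbf t$, an $\mathbb L_p$-comparison of $t^\omega$ with $\mathcal Z$, and some known properties of $\mathcal Z$.

**Annealed asymptotics.** For $\theta=h/L$, put $\mathbf t^\theta(n,y)=\mathbf t(n,y)e^{\theta y-n\chi\theta^2/2}$. Let $\mathbf g^\theta(n,\cdot)$ be the Gaussian density with mean $n\chi\theta$ and variance $n\chi$.

**Lemma 3.1.** *We have $\tau^{\mathsf a}=\tau-\mu$. For $|h|\le 3T_0^{-1}\sigma^{-1/4}$ and $0\le n\le3N_\sigma$,*
$$\|\mathbf t^\theta(n,\cdot)\|_{\ell^\infty}\le C(n+1)^{-1/2},\qquad\|\mathbf t^\theta(n,\cdot)\|_{\ell^2}\le C(n+1)^{-1/4}.$$
*For $n\ge1$, the difference $\mathbf t^\theta-\mathbf g^\theta$ obeys the same bounds with an extra factor $\sigma^{1/2}+1/n$.*

*Proof.* Put $\hat{\mathbf t}_n(\zeta)=\sum_y\mathbf t(n,y)e^{\zeta y}$, and define $\hat{\mathsf p}$ similarly. Then $\sum_ns^n\hat{\mathbf t}_n(\zeta)=1/(1-F(s,\zeta))$, where, by (2.5),
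$$F(s,\zeta)=\sum_{m,y}\mathbf f(m,y)s^me^{\zeta y}=s\,\hat{\mathsf p}(\zeta)+O(\sigma)\qquad(|s|\le e^c,\ |\operatorname{Re}\zeta|\le c).$$
For small $|\zeta|$, Rouché's theorem gives a single zero $s=e^{-\varphi(\zeta)}$ of $1-F$ in this disc. The function $\varphi$ is analytic and even, $\varphi(0)=0$, and $\varphi=\log\hat{\mathsf p}+O(\sigma)$. By the residue theorem,
$$\hat{\mathbf t}_n(\zeta)=r(\zeta)e^{n\varphi(\zeta)}+O(e^{-cn}),\qquad \varphi(\zeta)=\tfrac12\chi\zeta^2+O(\sigma|\zeta|^2+|\zeta|^4), \tag{3.1}$$
with $r=1+O(\sigma)$ analytic. If $\zeta=\theta+ik$ with $k\in[-\pi,\pi]$ bounded away from zero, then $|\hat{\mathsf p}(\zeta)|\le1-c$, and so $\hat{\mathbf t}_n(\zeta)=O(e^{-cn})$.

In the stated range, $n(\sigma\theta^2+\theta^4)\le C\sigma^{1/2}$. Therefore, for $|k|\le\pi$,
$$\Big|\sum_y\mathbf t^\theta(n,y)e^{iky}-e^{n\chi(i\theta k-k^2/2)}\Big|\le C\Big(\sigma^{1/2}+\frac1{n+1}\Big)e^{-cnk^2}.$$
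By Poisson summation, the subtracted term is the Fourier series of $\mathbf g^\theta(n,\cdot)$ up to $O(e^{-cn})$. Fourier inversion and Parseval's identity give the bounds.

For fixed $\sigma$, (3.1) also shows that $\sqrt n\,\mathbf t(n,y)$ is uniformly bounded and tends to a positive constant. In (2.7) the two factors of each term are independent, and $\mathbb Eb^\omega$ has total mass $\kappa+O(\sigma^{1/2})>0$ when $a=0$. Thus $\sqrt N\,\mathbb EG_{0,N}(0,0)$ has a positive limit, which gives $\tau^{\mathsf a}=\tau-\mu$. $\square$

**An $\mathbb L_p$-estimate.** Call $[a,a')$ a *block* if $(a'-a)/N_\sigma\in[T_0/3,2]$.

**Lemma 3.2.** *There is a coupling of $\omega$ and $W$ such that the following holds for all $p\ge2$, all blocks and all $x,y\in\mathbb Z$. For $0\le m\le a'-a$,*
$$\|t^\omega_{a+m,a'}(x,y)\|_p\le C_p(1+m)L^{-1}e^{-2|x-y|/L}. \tag{3.2}$$
*If $|x-y|\le\sigma^{-1/4}L$ and $m+|z|\le1/\sigma$, then*
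$$\|t^\omega_{a+m,a'}(x+z,y)-\mathcal Z_{a,a'}(x,y)\|_p\le C_p(1+m)\,\sigma^{1/16}g_{a,a'}(x,y). \tag{3.3}$$

This lemma is proved in Section 5.

**The stochastic heat equation.** Let $g(t,x)$ be the standard heat kernel. We use the following facts [AKQ2, MF, AJRS]. The field $\mathcal Z$ is given by its Wiener chaos series. It has a positive continuous version which satisfies the Chapman–Kolmogorov identity, and it is independent over disjoint time intervals.

For $t-s$ in a compact subset of $(0,\infty)$, the ratio $\tilde{\mathcal Z}(x,y)=\mathcal Z(s,x;t,y)/g(t-s,y-x)$ satisfies, uniformly in all arguments,
$$\|\tilde{\mathcal Z}^{\pm1}\|_p\le C_p,\qquad\|\tilde{\mathcal Z}(x,y)-\tilde{\mathcal Z}(x',y')\|_p\le C_p(|x-x'|+|y-y'|)^{1/4}. \tag{3.4}$$
By Kolmogorov's criterion, the oscillation of $\tilde{\mathcal Z}$ on a square of side $1/L$ has $\mathbb L_p$-norm at most $C_pL^{-1/5}$.

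### 3.2 A Single Block

With the constants of (2.7), put
$$\bar G_{a,a'}(x,y)=|t^\omega_{a,a'}(x,y)|+C\sigma^{1/2}\sum_{m,z}e^{-c(m+|z|)}\,|t^\omega_{a+m,a'}(x+z,y)| .$$
These kernels are stationary, and independent for disjoint blocks. We have $|G_{a,a'}|\le\bar G_{a,a'}$ for $a\ge1/\sigma$, and $|G_{0,a'}|\le\sigma^{-1}\bar G_{0,a'}$. By (3.2),
$$\sum_ye^{|x-y|/L}\,\mathbb E\bar G_{a,a'}(x,y)\le C. \tag{3.5}$$
By (3.4), the same bound holds for the supremum $\bar{\mathcal Z}_{a,a'}(x,y)$ of $\mathcal Z_{a,a'}$ over $[x,x+1]\times[y,y+1]$.

Let $\kappa_0=\kappa$, and let $\kappa_a=1$ for $a\ge1/\sigma$. For $|x-y|\le\sigma^{-1/4}L$,
$$\|(G_{a,a'}-\kappa_a\mathcal Z_{a,a'})(x,y)\|_p+\|(\bar G_{a,a'}-\mathcal Z_{a,a'})(x,y)\|_p\le C_p\,\sigma^{1/16}g_{a,a'}(x,y). \tag{3.6}$$
Indeed, (2.7) and (3.3) handle the terms with $m+|z|\le1/\sigma$. By (3.2), the other terms contribute $O(e^{-c/\sigma})$. This is negligible, since $g_{a,a'}(x,y)\ge\exp(-C\sigma^{-1/2})$.

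### 3.3 Concatenation of Blocks

Lemma 3.2 is uniform in the position of the block, so we may write the proof for the strip $[0,N)$. Divide this strip into $J=\lceil T\rceil$ blocks of nearly equal lengths. Denote the corresponding kernels by $G_i,\bar G_i,\mathcal Z_i,\bar{\mathcal Z}_i,g_i$. By (2.1) and Lemma 3.1,
$$\hat Z_{0,N}=G_1\cdots G_J .$$
Put $Q=\bar G_1\cdots\bar G_J$. By independence and (3.5),
$$\hat Z_{0,N}\le\sigma^{-1}Q,\qquad\mathbb EQ(x,y)\le C^Je^{-|x-y|/L}. \tag{3.7}$$

Let $|x|,|y|\le\sigma^{-1/10}L$. Expand $\hat Z_{0,N}$ as a sum over integer sequences $\lfloor x\rfloor=x_0,x_1,\dots,x_J=\lfloor y\rfloor$. Split the Chapman–Kolmogorov integral for $\mathcal Z_{0,N}(x,y)$ in the same way, according to the integer parts of the intermediate points. Call a sequence *tame* if all its jumps are at most $\sigma^{-1/4}L$, and *wild* otherwise.

**Tame sequences.** These stay in $[-L/\sigma,L/\sigma]$. Put $\varepsilon=10^{-3}$. Apply (3.4), (3.6) and Markov's inequality with large $p$, and take a union bound over polynomially many blocks and lattice points. With overwhelming probability,
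$$\mathcal Z_i(x',y')\ge\sigma^\varepsilon g_i(x',y'),\qquad G_i(\lfloor x'\rfloor,\lfloor y'\rfloor)=\kappa^{\mathbf 1_{\{i=1\}}}\,\mathcal Z_i(x',y')\big(1+O(\sigma^{1/16-2\varepsilon})\big) \tag{3.8}$$
for all $i$ and all real $x',y'$ in this interval with $|\lfloor x'\rfloor-\lfloor y'\rfloor|\le\sigma^{-1/4}L$. To pass from integer to real points we used the bound on the oscillation of $\tilde{\mathcal Z}$, and the fact that $g_i$ varies by a factor $1+O(\sigma)$ on the relevant unit squares.

All tame terms are therefore positive. The tame part of $\hat Z_{0,N}$ equals the tame part of $\kappa\mathcal Z_{0,N}$ times
$$1+O(J\sigma^{1/16-2\varepsilon})=1+o(\sigma^{1/100}).$$

**Wild sequences.** By (3.5), the sum of $\prod_i\bar G_i$ over the wild sequences starting at a given point has mean at most $C^J\exp(-\sigma^{-1/4})$. The same holds for $\bar{\mathcal Z}_i$. With overwhelming probability, the wild parts of $\hat Z_{0,N}$ and $\mathcal Z_{0,N}$ are thus at most $\exp(-\frac12\sigma^{-1/4})$, for all $x,y$ under consideration. The wild part of $g_{0,N}$ obeys the same bound.

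On the other hand, $g_{0,N}(x,y)\ge\exp(-C\sigma^{-1/5})$. By (3.8), the tame part of $\mathcal Z_{0,N}(x,y)$ is at least
$$\tfrac12\sigma^{\varepsilon J}g_{0,N}(x,y)\ge\exp(-C'\sigma^{-1/5}).$$
The wild parts are negligible in comparison, and (1.4) follows. $\square$

**Remark 3.3.** By (3.6), the same proof gives (1.4) with $Q$ in place of $\hat Z_{0,N}/\kappa$.

## 4 Proofs of Theorems A and B

We use the following results on (1.1) as $T\to\infty$.

- **(K1)** [ACQ, QS, Vi] The process $(T/2)^{-1/3}\big(\log\mathcal Z(0,0;T,2^{1/3}T^{2/3}y)+T/24\big)$ converges in law, locally uniformly, to $\mathcal A(y)-y^2$. Also, $\mathcal Z(0,0;T,y)$ has the law of $e^{-y^2/2T}\mathcal Z(0,0;T,0)$.
- **(K2)** [DT] For every $s>0$, $T^{-1}\log\mathbb E\,\mathcal Z(0,0;T,0)^s\to(s^3-s)/24$.
- **(K3)** [DZ] The probability density $\rho_T(y)\propto\mathcal Z(0,0;T/2,y)\mathcal Z(T/2,y;T,0)$ has an almost surely unique mode $X^*_T$, and $2^{1/3}T^{-2/3}X_T^*\Rightarrow\Xi$. Moreover, $\rho_T(X_T^*+\cdot)$ converges in law, locally uniformly, to a random probability density.

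### 4.1 Free Energy and Position of the Interface

Parts (i) and (ii) of Theorem A follow at once from Theorem C, together with the continuity of $\mathcal Z$ and (K1) respectively.

For (iii), put $n=N/2$. We first claim that
$$\mathbb Q_N^\omega\big((n,z)\in\Gamma\big)\le C\sum_{y,y'}e^{-c|y-z|-c|z-y'|}\,\frac{\hat Z_{0,n}(0,y)\,\hat Z_{n,N}(y',0)}{\hat Z_{0,N}(0,0)} . \tag{4.1}$$

For polymers, cut the path at its first entrance into column $n$, at a visit to $(n,z)$, and at its last subsequent entrance into column $n$ from the left, if there is one. The two middle parts are bounded by the Green function of a killed walk.

For the Ising model, let $v=(n,z)$, and let $v_-,v_+$ be the endpoints of the interface. The edges separating opposite spins have the law of the odd edges of a random current with sources $v_\pm$ in the dual model. The switching lemma [Ai] gives
$$\mathbb Q^\omega_N(v\in\Gamma)\le\langle s_{v_-}s_v\rangle^*\langle s_vs_{v_+}\rangle^*/\langle s_{v_-}s_{v_+}\rangle^* .$$
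The Lieb–Simon inequality [Li, DCT] states that, for $v_\pm\in S$ and $v\notin S$,
$$\langle s_{v_\pm}s_v\rangle^*\le\sum_{w\in S,\ w'\notin S,\ w\sim w'}\langle s_{v_\pm}s_w\rangle^*_S\;q_{ww'}\,\langle s_{w'}s_v\rangle^* .$$
Apply it with $S$ the part of the strip on either side of column $n$. By Griffiths' inequalities, the last factor is dominated by a correlation in a homogeneous high-temperature model, and so decays exponentially. Together with (1.2) and monotonicity in the domain, this proves (4.1).

Consider the terms of (4.1) in which $|y|$ or $|y'|$ exceeds $\sigma^{-1/10}L-1$. By (3.7), their numerators, summed also over $z$, have mean at most $\exp(-\frac12\sigma^{-1/10})$. By Theorem C and (K1), the denominator exceeds $L^{-1}e^{-T}$ with probability tending to one. These terms therefore contribute $o(1)$ in total, in probability.

For the remaining terms, apply Theorem C to the three strips. Since $\mathcal Z$ is continuous, (1.4) shows that $\log\hat Z_{n,N}(\cdot,0)$ changes by at most $2\sigma^{1/100}$ between neighbouring integers. We may thus replace $y'$ by $y$ in $\hat Z_{n,N}$, at the cost of halving $c$. Using (1.4) again, these terms are bounded by
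$$C\sum_ye^{-c|y-z|/2}\int_{y/L}^{(y+1)/L}\rho_T .$$
Summing over $z$ gives, for each $K\ge1$,
$$\mathbb Q_N^\omega\big(\exists z:\ (n,z)\in\Gamma,\ |z-LX_T^*|>KL\big)\le C\int_{|y-X_T^*|>K/2}\rho_T(y)\,dy+o(1),$$
where $o(1)$ tends to zero in probability. By (K3), the right-hand side is small with high probability when $K$ is large.

Let $X_N(\omega)$ be a $\mathbb Q_N^\omega$-median of the height of the highest point of $\Gamma$ in column $n$. Then $X_N/L-X_T^*$ is tight. Part (iii) follows from (K3) and the identity $LT^{2/3}=(\chi\sigma^2A^2N^2)^{1/3}$. $\square$

### 4.2 The Gap Between the Surface Tensions

Take $N=\lfloor\sigma^{-1/20}N_\sigma\rfloor$. By (1.3), we must show that $N(\tau^{\mathsf q}-\tau^{\mathsf a})/T\to1/24$.

**Upper bound.** Apply Jensen's inequality to the Chapman–Kolmogorov integral over $J$ blocks. By (3.4), the negative part of $T^{-1}\log\mathcal Z(0,0;T,0)$ is bounded in $\mathbb L_2$. The positive part is bounded in $\mathbb L_2$ by the first moment. By (K1), this variable therefore tends to $-1/24$ in $\mathbb L_1$.

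On the exceptional event of Theorem C we use $|\log\hat Z_{0,N}(0,0)|\le CN$. Since $\log L=o(T)$, we obtain
$$-N(\tau^{\mathsf q}-\tau^{\mathsf a})\ge\mathbb E\log\hat Z_{0,N}(0,0)=-T/24+o(T).$$

**Lower bound.** We use fractional moments, as in [CV, Na]. The kernel $\hat Z_{0,kN}$ is bounded by $\sigma^{-1}$ times a product of $k$ independent copies of $Q$. For $\vartheta\in(0,1)$, subadditivity of $x\mapsto x^\vartheta$ and Jensen's inequality give, as $k\to\infty$,
$$-N(\tau^{\mathsf q}-\tau^{\mathsf a})\le\vartheta^{-1}\log\sum_y\mathbb EQ(0,y)^\vartheta . \tag{4.2}$$
Fix $\eta>0$ small and $K$ large, and choose $\vartheta=K\log(1/\sigma)/T$.

By (3.7) and Jensen's inequality, the terms with $|y|>\sigma^{-1/10}L$ contribute less than any power of $\sigma$.

There are at most $\sigma^{-3}$ other terms. For each of them, Remark 3.3, (K1), and (K2) with small $s$ show that $Q(0,y)\le e^{-(1/24-\eta)T}$ with overwhelming probability. By Hölder's inequality and (3.7), the complementary event again contributes less than any power of $\sigma$.

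The sum in (4.2) is thus at most $2\sigma^{-3+K(1/24-\eta)}$. It follows that
$$\liminf_{\sigma\to0}N(\tau^{\mathsf q}-\tau^{\mathsf a})/T\ge\tfrac1{24}-\eta-3/K .$$
Letting $\eta\to0$ and $K\to\infty$ proves Theorem B. $\square$

## 5 Proof of the $\mathbb L_p$-Estimate

We expand both $t^\omega$ and $\mathcal Z$ in multilinear series, and compare each with a series whose kernels are constant on mesoscopic boxes. Such coarse-graining of chaos expansions is familiar from [AKQ1, CSZ].

### 5.1 Preliminaries

**Lemma 5.1.** *Attach independent random elements to the sites of $\mathbb Z^2$. For $1\le j\le k$ and $v=(n,x)$, let $X^j_v$ be a centred function of the elements in $[n,n+m_j)\times[x-r_j,x+r_j]$, where $m_j,r_j\ge1$. Assume that $\|X_v^j\|_p\le\epsilon_j$, with $p\ge2$. Let $\Phi(v_1,\dots,v_k)$ be deterministic, and zero unless $n_{j+1}\ge n_j+m_j$ for all $j<k$. Then*
$$\Big\|\sum_{v_1,\dots,v_k}\Phi\prod_jX^j_{v_j}\Big\|_p\le\|\Phi\|_{\ell^2}\prod_jC_p(m_jr_j)^{1/2}\epsilon_j .$$

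*Proof.* By approximation we may assume that $\Phi$ has finite support. Write the sum as $\sum_vY_vX_v^k$, where $Y_{(n,x)}$ depends only on the columns $<n$. Split the sites into residue classes modulo $(m_k,2r_k+1)$. Within a class, taken in lexicographic order, the terms are martingale differences. The inequalities of Burkholder and Minkowski, followed by Cauchy–Schwarz over the classes, give
$$\Big\|\sum_vY_vX_v^k\Big\|_p^2\le C_p^2\,m_kr_k\,\epsilon_k^2\sum_v\|Y_v\|_p^2 .$$
Now induct on $k$. $\square$

Next consider kernels $\psi(w,w')$, with $w=(t,x)$ and $w'=(t+r,x')$ in $\mathbb R^2$, which vanish for $r<0$. Let $[\![\psi]\!]$ be the smallest number such that, for all $t$ and all $0<r\le2$:

- $|\psi|\le[\![\psi]\!]\,r^{-5/8}$;
- the $L^2$ norm of $\psi$ in either space variable, with the other one fixed, is at most $[\![\psi]\!]\,r^{-3/8}$.

**Lemma 5.2.** *If the time from $w_0$ to $w_{k+1}$ lies in $[T_0/3,2]$, then*
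$$\Big\|\prod_{j=0}^k\psi_j(w_j,w_{j+1})\Big\|_{L^2(dw_1\cdots dw_k)}\le C^{k+1}(k!)^{-1/8}\prod_j[\![\psi_j]\!] .$$

*Proof.* The longest time increment is at least $T_0/(3(k+1))$. Bound the corresponding factor by its supremum. Then integrate the space variables, starting next to this factor and moving outwards. What remains is the integral of $\prod r_j^{-3/4}$ over the other $k$ increments. It is at most $2^{k/4}\Gamma(1/4)^k/\Gamma(1+k/4)$. $\square$

### 5.2 Sinai's Expansion

For $w=(t,x)$, let $\hat w=(\lfloor N_\sigma t\rfloor,\lfloor Lx\rfloor)$. By (1.3), each lattice site corresponds to a cell of area
$$(N_\sigma L)^{-1}=(\sigma A/L)^2 . \tag{5.1}$$
Fix $h$ as in Lemma 3.1, and let $\theta=h/L$. For a piece $\pi$ with length $m_\pi$ and displacement $y_\pi$, set
$$\delta_\pi(v)=e^{\theta y_\pi-m_\pi\chi\theta^2/2}\big(f_\pi^\omega(v)-\mathbb Ef^\omega_\pi(v)\big),\qquad\psi_\pi(w,w')=L\,\mathbf t^\theta\big(\hat w'-\hat w-(m_\pi,y_\pi)\big)\mathbf 1_{\{r\ge0\}}.$$
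By (2.5),
$$\sum_\pi e^{c|\pi|}\|\delta_\pi\|_\infty\le C\sigma . \tag{5.2}$$

Use Lemma 3.1 and the inequality $n-m+1\ge(n+1)/(m+1)$, valid for $n\ge m$. They show that the supremum and the $L^2$ norms of $\psi_\pi$ at time increment $r$ are at most
$$C(1+m_\pi)r^{-1/2}\quad\text{and}\quad C(1+m_\pi)r^{-1/4}. \tag{5.3}$$
In particular, $[\![\psi_\pi]\!]\le C(1+m_\pi)$.

Let $w_0$ and $w_{k+1}$ be the rescaled points $(a,x)$ and $(a',y)$. Define $\psi_{\pi_0}$ as above, with the shift $(m,z)$ of Lemma 3.2. Put
$$\Phi_{\boldsymbol\pi}=\prod_{j=0}^k\psi_{\pi_j}(w_j,w_{j+1}),\qquad\Theta_{m,z}=e^{\theta(y-x-z)-(a'-a-m)\chi\theta^2/2}.$$
The function $\Phi_{\boldsymbol\pi}$ depends only on the sites $v_j=\hat w_j$. Write each weight in $t^\omega$ as its mean plus its fluctuation, and resum the means. This gives
$$\Theta_{m,z}\,L\,t^\omega_{a+m,a'}(x+z,y)=\sum_{k\ge0}\ \sum_{\pi_1,\dots,\pi_k}\ \sum_{v_1,\dots,v_k}\Phi_{\boldsymbol\pi}\prod_{j=1}^k\frac{\delta_{\pi_j}(v_j)}L . \tag{5.4}$$
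By Lemma 5.1 and (5.1), the innermost sum has $\mathbb L_p$-norm at most
$$\|\Phi_{\boldsymbol\pi}\|_{L^2}\prod_{j=1}^k\frac{C_p\,|\pi_j|\,\|\delta_{\pi_j}\|_\infty}{\sigma}. \tag{5.5}$$

By Lemma 5.2 and (5.2), the $k$-th term of (5.4) has norm at most $(1+m)C_p^{k+1}(k!)^{-1/8}$. This is summable in $k$. Taking $h=\pm2$ and $z=0$ proves (3.2).

Put $\ell=\lceil1/\sigma\rceil$. The same bounds show that the terms containing a piece with $|\pi_j|>\ell$ contribute $O((1+m)e^{-c/\sigma})$. We discard these terms from now on.

### 5.3 Coupling of the Noises

Partition $\mathbb Z^2$ into $\ell\times\ell$ boxes $B$. Identify each box with the union of its cells, which has diameter $O(\sigma)$. Write $\omega_{v,j}$ for the variable of type $j$ attached to $v$, and put
$$Y_0(B)=-\frac\sigma L\sum_{v\in B}\sum_jA_j\,\omega_{v,j},\qquad Y(B)=\frac1L\sum_{v\in B}\sum_{|\pi|\le\ell}\delta_\pi(v).$$

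By (5.1), $Y_0(B)$ has the same variance as $W(B)$. By the Komlós–Major–Tusnády theorem [KMT], a sum of $n\ge2$ bounded centred i.i.d. variables can be coupled with a centred Gaussian of the same variance, with error at most $C_p\log n$ in each $\mathbb L_p$. Couple $Y_0(B)$ and $W(B)$ in this way, independently for different boxes. Complete the family $(W(B))$ to a white noise using independent randomness. This is the coupling of Lemma 3.2. It depends neither on $h$ nor on the block.

We claim that
$$\|Y(B)-W(B)\|_p\le C_p\,\sigma^{1/2}\|W(B)\|_2 . \tag{5.6}$$

For a piece with $I=\{\iota\}$, subtract from $\delta_\pi(v)$ its linear part $-\sigma\alpha(\pi)\omega_{\iota+v}$. For other pieces subtract nothing. By (2.5), and since $|\mu|+|\theta|\le C\sigma$, the remainders satisfy (5.2) with $\sigma^2$ in place of $\sigma$. They are centred, so by Lemma 5.1 they contribute at most $C_p\sigma\|W(B)\|_2$.

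If $\iota$ has type $j$, then $\sum_{v\in B}\omega_{\iota+v}$ and $\sum_{v\in B}\omega_{v,j}$ differ by a sum of at most $C|\pi|\ell$ independent centred terms. By (2.6), the linear parts therefore add up to $Y_0(B)$, with an error of at most $C_p\ell^{-1/2}\|W(B)\|_2$. The coupling error is smaller still, and (5.6) follows.

### 5.4 Comparison of the Two Series

Put $g_h(t,x)=g(t,x-ht)$. The chaos series of (1.1), after tilting, is
$$\Theta_{0,0}\,L\,\mathcal Z_{a,a'}(x,y)=\sum_{k\ge0}\int\prod_{j=0}^kg_h(w_{j+1}-w_j)\,W(dw_1)\cdots W(dw_k), \tag{5.7}$$
where $g_h$ vanishes at negative times.

Let $[w]$ be the lower left corner of the box containing $w$. Define $\psi_\square(w,w')=g_h([w']-[w])$ if the time from $[w]$ to $[w']$ is at least $\sigma^{1/2}$, and $\psi_\square=0$ otherwise. For shifts of size at most $\ell$,
$$[\![\psi_\pi-\psi_\square]\!]\le C(1+m_\pi)\sigma^{1/16},\qquad[\![g_h-\psi_\square]\!]\le C\sigma^{1/16}. \tag{5.8}$$
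There are two ranges of the time increment $r$ to check.

*Case 1: $r\le2\sigma^{1/2}$.* Each of the three kernels separately satisfies (5.3). Compared with the definition of $[\![\cdot]\!]$, this gains a factor $r^{1/8}\le C\sigma^{1/16}$.

*Case 2: $r>2\sigma^{1/2}$.* By Lemma 3.1, we may replace $\mathbf t^\theta$ by $\mathbf g^\theta$ at a cost $O(\sigma^{1/2})$. Each kernel then has the form $g_h(w'-w+O(\sigma))$. By the mean value theorem, it differs from $g_h(w'-w)$ by at most
$$C\,\frac{\sigma(1+|h|)}{r}\;r^{-1/2}\exp\Big(-\frac{(x'-x-hr)^2}{8r}\Big).$$
The first fraction is $O(\sigma^{1/4})$. This proves (5.8).

Let $\Phi_\square=\prod_{j=0}^k\psi_\square(w_j,w_{j+1})$. It vanishes unless consecutive points are many boxes apart in time, so it satisfies the support condition of Lemma 5.1 for all retained pieces.

Replace the kernels in both (5.4) and (5.7) by $\Phi_\square$. Change one factor at a time, and use (5.8) and Lemma 5.2. For (5.4) we apply (5.5) to the difference of the kernels, and for (5.7) we apply hypercontractivity. In both cases the $k$-th term changes in $\mathbb L_p$ by at most
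$$(1+m)\,\sigma^{1/16}\,C_p^{k+1}(k!)^{-1/8}. \tag{5.9}$$

The $k$-th terms have now become
$$\sum_{B_1,\dots,B_k}\Phi_\square\prod_jY(B_j)\qquad\text{and}\qquad\sum_{B_1,\dots,B_k}\Phi_\square\prod_jW(B_j).$$
Replace $Y$ by $W$ one factor at a time, and apply Lemma 5.1 on the lattice of boxes. The independent elements are the pairs $(\omega|_B,W(B))$. The variable $Y(B)$ involves only $B$, its two vertical neighbours, and the three boxes immediately to their right. By (5.6) and Lemma 5.2, the error is again bounded by (5.9).

Summing over $k$, the left-hand sides of (5.4) and (5.7) differ in $\mathbb L_p$ by at most $C_p(1+m)\sigma^{1/16}$.

Finally, put $S=(a'-a)/N_\sigma$ and choose $h=(y-x)/(LS)$. Under the assumptions of (3.3), $|h|\le3T_0^{-1}\sigma^{-1/4}$, and
$$\Theta_{0,0}\,L\,g_{a,a'}(x,y)=(2\pi S)^{-1/2},\qquad\Theta_{m,z}/\Theta_{0,0}=1+O(\sigma^{3/4}).$$
Dividing by $\Theta_{0,0}L$ gives (3.3). This completes the proof of Lemma 3.2. $\square$

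## References

- [ACQ] G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions, *Comm. Pure Appl. Math.* 64 (2011).
- [Ai] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).
- [AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.
- [AKQ1] T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension 1+1, *Ann. Probab.* 42 (2014).
- [AKQ2] T. Alberts, K. Khanin, J. Quastel, The continuum directed random polymer, *J. Stat. Phys.* 154 (2014).
- [CSZ] F. Caravenna, R. Sun, N. Zygouras, Polynomial chaos and scaling limits of disordered systems, *J. Eur. Math. Soc.* 19 (2017).
- [CV] F. Comets, V. Vargas, Majorizing multiplicative cascades for directed polymers in random media, *ALEA* 2 (2006).
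- [DCT] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* 343 (2016).
- [DT] S. Das, L.-C. Tsai, Fractional moments of the stochastic heat equation, *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021).
- [DZ] S. Das, W. Zhu, Localization of the continuum directed random polymer, arXiv:2203.03607.
- [GI] L. Greenberg, D. Ioffe, On an invariance principle for phase separation lines, *Ann. Inst. H. Poincaré Probab. Statist.* 41 (2005).
- [GT] Y. Gu, L.-C. Tsai, Another look into the Wong–Zakai theorem for stochastic heat equation, *Ann. Appl. Probab.* 29 (2019).
- [HH] D. Huse, C. Henley, Pinning and roughening of domain walls in Ising systems due to random impurities, *Phys. Rev. Lett.* 54 (1985).
- [HP] M. Hairer, É. Pardoux, A Wong–Zakai theorem for stochastic PDEs, *J. Math. Soc. Japan* 67 (2015).
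- [IV1] D. Ioffe, Y. Velenik, Crossing random walks and stretched polymers at weak disorder, *Ann. Probab.* 40 (2012).
- [IV2] D. Ioffe, Y. Velenik, An almost sure CLT for stretched polymers, *Electron. J. Probab.* 18 (2013).
- [KLM] W. Kager, M. Lis, R. Meester, The signed loop approach to the Ising model: foundations and critical point, *J. Stat. Phys.* 152 (2013).
- [KMT] J. Komlós, P. Major, G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. II, *Z. Wahrsch. Verw. Gebiete* 34 (1976).
- [KQ] A. Krishnan, J. Quastel, Tracy–Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder, *Ann. Appl. Probab.* 28 (2018).
- [KW] M. Kac, J. Ward, A combinatorial solution of the two-dimensional Ising model, *Phys. Rev.* 88 (1952).
- [Li] E. Lieb, A refinement of Simon's correlation inequality, *Comm. Math. Phys.* 77 (1980).
- [Lis] M. Lis, The fermionic observable in the Ising model and the inverse Kac–Ward operator, *Ann. Henri Poincaré* 15 (2014).
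- [MF] G. Moreno Flores, On the (strict) positivity of solutions of the stochastic heat equation, *Ann. Probab.* 42 (2014).
- [Na] M. Nakashima, Free energy of directed polymers in random environment in 1+1-dimension at high temperature, *Electron. J. Probab.* 24 (2019).
- [QRV] J. Quastel, A. Ramírez, B. Virág, KPZ fluctuations in the planar stochastic heat equation, preprint (2022).
- [QS] J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, *J. Amer. Math. Soc.* 36 (2023).
- [Ra] J. Ransford, Universality of directed polymers in the intermediate disorder regime, preprint (2024).
- [Si] Ya. Sinai, A remark concerning random walks with random potentials, *Fund. Math.* 147 (1995).
- [Vi] B. Virág, The heat and the landscape I, arXiv:2008.07241.
- [Wo] M. Wouts, Surface tension in the dilute Ising model. The Wulff construction, *Comm. Math. Phys.* 289 (2009).
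- [Zy] N. Zygouras, Strong disorder in semidirected random polymers, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).
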